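# The logarithmic delay and the limiting profile of the accelerating cane toads front

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the local cane toads equation with unbounded motility, the position of the front was known only to leading order. We determine it to within $o(1)$ in the intrinsic distance, and we prove convergence to the critical Fisher–KPP wave. For the motility $D(\theta)=\theta$ and localized data, the front is at $\frac43t^{3/2}-\frac52t^{1/2}\log t+(c+o(1))t^{1/2}$. For front-like data, $\frac52$ is replaced by $2$. We also extend the leading-order theorem of Henderson, Perthame and Souganidis to arbitrary initial sets and to motilities that are not regularly varying.

## 1. Introduction

We study
$$u_t=Lu+f(u),\qquad L=D(\theta)\partial_x^2+\partial_\theta^2,\qquad z=(x,\theta)\in\Omega=\mathbb R\times[1,\infty),$$
with $u_\theta=0$ at $\theta=1$ and a Borel initial datum $0\le u_0\le1$. The trait variable has been translated so that it starts at $1$. The motility $D$ is continuous on $[1,\infty)$ and positive on $(1,\infty)$. The nonlinearity satisfies
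$$f\in C^2[0,1],\qquad f(0)=f(1)=0,\qquad f>0\text{ on }(0,1),\qquad f'\le f'(0)=1,$$
as $u(1-u)$ does.

Let $U$ be the critical wave. It is the decreasing solution of $U''+2U'+f(U)=0$ with $U(-\infty)=1$, translated so that $U(\xi)\sim\xi e^{-\xi}$ at $+\infty$. For $0<\mu<1$, the position of the front is
$$X_\mu(t)=\sup\{x:\ \sup_\theta u(t,x,\theta)\ge\mu\}.$$

### Previous results

For $D(\theta)=\theta$, the law $X_\mu(t)\sim\frac43t^{3/2}$ was predicted in [B+]. It was proved by Berestycki, Mouhot and Raoul [BMR] and by Bouin, Henderson and Ryzhik [BHR1].

Henderson, Perthame and Souganidis [HPS] treat motilities that are regularly varying of index $p>0$. They rescale $t$ and $\theta$ by $1/\varepsilon$ and $x$ by $\sqrt{D(1/\varepsilon)}/\varepsilon$. The rescaled datum is a fixed continuous function whose positivity set $\mathcal O$ is convex, $C^3$, and contained in a half-strip. Let $\bar d$ be the distance for the metric $\mathrm dx^2/\theta^p+\mathrm d\theta^2$. Their main theorem, in its geometric form, says that the rescaled solution tends to $1$ where $\bar d(z,\mathcal O)<2t$ and to $0$ where $\bar d(z,\mathcal O)>2t$. For fixed compactly supported data they derive, by an argument they describe as not rigorous,
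$$X_\mu(t)\sim c_p\,t\sqrt{D(t)},\qquad c_p=\frac{2^{2+p/2}}{2+p}\left(\frac{\Gamma(\frac12+\frac1p)}{\sqrt\pi\,\Gamma(1+\frac1p)}\right)^{p/2}.\tag{1.1}$$

All these results locate the front to within $o(t)$ in the intrinsic distance. Logarithmic corrections are known on the line [Br], in $\mathbb R^N$ [Ga, RRR], in hyperbolic space [GGQ], and for the cane toads equation with bounded traits [BHR2], where there is no acceleration. I know of no result giving the second term or the profile of the accelerating front.

### New results

The sharp results use the following hypothesis.

**(H)** There is a positive $F\in C^4(0,\infty)$ with $F'>0$ such that $\ell=2F/F'$ satisfies, for some $c,C>0$,
$$\ell(0+)=0,\qquad c\le\ell'\le C,\qquad \theta|\ell''|+\theta^2|\ell'''|\le C,$$
and $D/F=1+O(\theta^{-1-c})$ as $\theta\to\infty$.

This holds for $D=(\theta+b)^p$ with $b\ge-1$, and for $D=\theta^p\log^q(1+\theta)$, whenever $p>0$. To obtain $F$, modify $2D/D'$ on a bounded interval. Hypothesis (H) does not require regular variation.

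Let $d(z)$ be the distance from the origin to $z$ in the half-plane $\{\theta>0\}$ with the metric $\mathrm dx^2/F+\mathrm d\theta^2$. Define the angle $\varphi\in(-\pi,\pi)$ and the spreading factor $J$ of the geodesics by
$$(\sqrt F\,d_x,\ d_\theta)=(\sin\varphi,\cos\varphi),\qquad J=\sqrt F/\varphi_x .$$
Section 3 gives explicit formulas for them. Put
$$G_0=J^{-1/2}e^{-d},\qquad G_1(x,\theta)=\int_x^\infty G_0(x',\theta)\,\mathrm dx',\qquad \rho_j=-\log G_j .$$

We consider two classes of data. Let $h_0=e^{-c|x|}\mathbf 1_{\theta\le\bar\theta}$ and $h_1=e^{-cx_+}\mathbf 1_{\theta\le\bar\theta}$, with $c>0$ and $\bar\theta$ arbitrary.

* **Type 0 (localized):** $u_0\le Ch_0$, and $u_0$ is not a.e. zero.
* **Type 1 (front-like):** $u_0\le Ch_1$, and $u_0(x,\cdot)\to u_-$ uniformly as $x\to-\infty$, where $u_-$ is not a.e. zero.

**Theorem 1.** *Assume (H), and let $u_0$ be of type $j\in\{0,1\}$. There is a constant $c_\infty$ such that, with*
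$$\xi=\rho_j(z)-2t+\tfrac32\log t+c_\infty,$$
*the following hold.*

*(i) For each $\varepsilon>0$ there is $A$ such that, for $t\ge A$ and all $z\in\Omega$, we have $u\ge1-\varepsilon$ if $\xi\le-A$, and $u\le\varepsilon$ if $\xi\ge A$.*

*(ii) As $A\to\infty$,*
$$\sup_{t\ge A,\ \theta\ge A,\ x\in\mathbb R}|u(t,x,\theta)-U(\xi)|\to0 .$$

The condition $\theta\ge A$ excludes a boundary layer, in which the wave does not satisfy the Neumann condition. Within each type, the datum enters through a single constant. In $\mathbb R^N$ the corresponding shift is a function of the direction [RRR].

For $D=F=\theta$ one has $d=\theta+Z^2$, where $Z^3+3\theta Z=3x$ [BHR1], and $J=d^2/2$. Localized data then give the limit $U(d-2t+\frac52\log t+\text{const})$.

To state the consequence in physical space, put
$$\Sigma(\lambda)=\int_0^\infty(1-\lambda^2F)_+^{1/2}\,\mathrm d\theta,\qquad \mathcal X(r)=\max_{\lambda>0}\frac{r-\Sigma(\lambda)}{\lambda}.$$

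**Corollary 2.** *Under the same assumptions,*
$$X_\mu(t)=\mathcal X\Big(2t-2\log t-\tfrac{1-j}2\log D(t)+U^{-1}(\mu)+c_*(t)+o(1)\Big).$$
*Here $c_*(t)$ is bounded and independent of $\mu$. It can be taken constant if $\theta F'/F$ converges. For $D=(\theta+b)^p$ there is a constant $c_*$ such that*
$$X_\mu(t)=c_pt^{1+p/2}-\tfrac{2+p}4c_p\,t^{p/2}\Big[\big(2+\tfrac{(1-j)p}2\big)\log t-U^{-1}(\mu)-c_*+o(1)\Big].$$
*In particular, for $D=\theta$,*
$$X_\mu(t)=\tfrac43t^{3/2}-\tfrac{5-j}2\,t^{1/2}\log t+\big(U^{-1}(\mu)+c_*+o(1)\big)t^{1/2}.$$

Hypothesis (H) excludes strongly oscillating motilities, such as the example $\theta(1+\log(1+\theta)+\sin\theta)$ of [HPS]. For these I obtain only the leading order, but under weaker assumptions than [HPS]. Let $\operatorname{dist}$ be the distance on $\Omega$ for the metric $\mathrm dx^2/D+\mathrm d\theta^2$, and let $B(z,r)$ denote its balls.

**Theorem 3.** *Assume only that, as $\theta\to\infty$, $D(\theta)\to\infty$ and $D(\theta+h)/D(\theta)\to1$ locally uniformly in $h$. For each $\varepsilon\in(0,\frac12)$ there is $T=T(\varepsilon,D,f)$ such that every solution satisfies, for $t\ge T$:*

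*(i) $u(t,z)\le\varepsilon$ if $\operatorname{dist}(z,\operatorname{supp}u_0)\ge(2+\varepsilon)t$;*

*(ii) $u(t,z)\ge1-\varepsilon$ if $\operatorname{dist}(z,z')\le(2-\varepsilon)t$ for some $z'$ with $u_0\ge\varepsilon$ on $B(z',1)$.*

Section 9 shows that this contains the main theorem of [HPS], with no condition on the open set $\mathcal O$, and that it proves (1.1). It also covers motilities such as $\log\theta$ and $e^{\sqrt\theta}$. Its conclusion fails for $D=e^\theta$.

### Method and credits

The function $G_0$ is the classical geometric-optics approximate solution of $LG=G$. In the variable $\rho_j$ the equation is therefore nearly one-dimensional.

Barriers built from the Dirichlet heat equation come from [HNRR]. Reading the shift in the diffusive zone and transferring it to the front is the strategy of [NRR]. The conditionally Gaussian representation of the diffusion is used in [BMR], and the device of raising paths in the trait variable appears in [HPS].

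The additional ingredients here are the geometric estimates and a corrector for the Neumann boundary. We also show that the shift is determined near the $\theta$-axis, and that translates of one barrier in $x$ carry it to every direction.

## 2. Preliminaries

We write $c,C$ for positive constants, and $A\asymp B$ when the ratio lies between two such constants. Put $\mathcal M=\partial_t-L-1$ and $\mathcal Ra=a_t-La-f(a)$.

The operator $L$ generates the non-exploding diffusion $z_t=(x_t,\theta_t)$, where
$$\theta_t=1+|\theta-1+\sqrt2\,\mathsf B_t|$$
and $\mathsf B$ is a Brownian motion. Given $\mathsf B$, the increment $x_t-x$ is a centred Gaussian of variance $2\int_0^tD(\theta_\tau)\,\mathrm d\tau$. Let $P_t$ be the semigroup.

By the solution we mean the unique solution with values in $[0,1]$ of $u(t)=P_tu_0+\int_0^tP_{t-\tau}f(u(\tau))\,\mathrm d\tau$. It agrees with the classical solution when there is one, and it is a strong solution in the interior. It is monotone in $u_0$. For $t>0$ it has a positive lower bound on compact sets, unless $u_0=0$ a.e. The maximum principle for bounded functions holds by Itô's formula. Since $f'\le1$, two solutions satisfy
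$$|u-\tilde u|(t)\le e^tP_t|u_0-\tilde u_0|.\tag{2.1}$$

**Lemma 4.** *Let $Q$ be a closed region of $[s,\infty)\times\Omega$. Let $a,w$ be bounded $C^{1,2}$ functions on $Q$ with $0\le a\le1$ and $w\ge0$. Fix a sign, and suppose that:*

* *$\mathcal Mw\pm\mathcal Ra\ge0$ in $Q$;*
* *$(w\pm a)_\theta\le0$ at $\theta=1$;*
* *$\pm(u-a)\le w$ at $t=s$ and on the relative boundary of $Q$.*

*Then $\pm(u-a)\le w$ in $Q$. The same holds if $a$ is another solution.*

*Proof.* Write $f(u)-f(a)=q\,(u-a)$, where $q$ is bounded and $q\le1$. Then $h=\pm(u-a)-w$ satisfies $h_t-Lh\le q(h+w)-w\le qh$, and $h_\theta\ge0$ at $\theta=1$. Apply the maximum principle. ∎

We also use the *hair-trigger effect*: if $u_0$ is not a.e. zero, then $u\to1$ locally uniformly. To see this, let $q=\inf_{0<v\le1-\varepsilon}f(v)/v>0$. Consider $\phi=\cos(b'x)\cos(b(\theta-1))$ on the box $|x|\le\pi/(2b')$, $1\le\theta\le1+\pi/(2b)$. Taking $b$ and then $b'$ small gives $L\phi\ge-q\phi/2$. So $\min(ce^{qt/2},1-\varepsilon)\phi$ is a subsolution, and it lies below $u$ at $t=1$ if $c$ is small. The claim follows because $\varepsilon,b,b'$ can be arbitrarily small.

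## 3. Geometry

Assume (H) in Sections 3–8. Then $\ell\asymp\theta$. Hence $F$ is a bijection of $(0,\infty)$, $|F^{(k)}|\le CF\theta^{-k}$ for $k\le4$, and
$$(\theta/\theta')^C\le F(\theta)/F(\theta')\le(\theta/\theta')^c\qquad(\theta\le\theta').$$
Put
$$y=\sqrt{F(\theta)},\qquad\nabla=(\nabla_1,\nabla_2)=(y\partial_x,\partial_\theta),\qquad\lambda=d_x,\qquad\sigma=\sqrt{F(\theta)/F(d)}.$$
Since $d\ge\theta$, we have $\sigma\le(\theta/d)^c$.

**Lemma 5.** *The functions $d$ and $J$ are $C^2$ on $\{\theta>0\}$ and even in $x$. They satisfy*
$$\lambda_x=\cos\varphi/J,\qquad\lambda_\theta=-\lambda F/J,\tag{3.1}$$
$$J\asymp dF(d),\qquad x\asymp\lambda J,\qquad|\lambda|\le CF(d)^{-1/2},\tag{3.2}$$
$$|\nabla_1\log J|\le C\sigma/d,\qquad|\nabla_2\log J|\le C\sigma/\theta,\qquad|\nabla_i^2\log J|\le C\sigma/\theta^2.\tag{3.3}$$
*Moreover, $\theta\asymp d$ if $|\varphi|\le3\pi/4$, and $\lambda^2F(d)\asymp1$ if $|\varphi|\ge\pi/4$.*

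*Proof.* We first use $\varphi$ and $\lambda$ as parameters, and then identify them with the quantities defined above.

**Parametrization.** Let $\ell_k=(\ell\partial_\theta)^k\ell$, and write $\ell_k[y]$ when it is regarded as a function of $y$. By (H), $\ell_1\asymp\ell$ and $|\ell_2|+|\ell_3|\le C\ell$. Since $y\partial_y=\ell\partial_\theta$, we get $q^C\le\ell[qR]/\ell[R]\le q^c$ for $0<q\le1$.

For $\theta>0$ and $0<\varphi<\pi$, put $R=y/\sin\varphi$, $\lambda=1/R$, and
$$x=R\int_0^\varphi\ell[R\sin\psi]\sin\psi\,\mathrm d\psi,\qquad r_k=\int_0^\varphi\ell_k[R\sin\psi]\frac{\mathrm d\psi}{\sin\psi}.\tag{3.4}$$
Integrating $\partial_\psi(\ell[R\sin\psi]\cos\psi)$ gives
$$r_1-\ell\cos\varphi=\int_0^\varphi(\ell+\ell_1)[R\sin\psi]\sin\psi\,\mathrm d\psi.\tag{3.5}$$
Therefore
$$\begin{aligned}\mathrm dx&=R(r_1-\ell\cos\varphi)\,\mathrm d\log R+R\ell\sin\varphi\,\mathrm d\varphi,\\ \mathrm d\theta&=\ell\,\mathrm d\log R+\ell\cot\varphi\,\mathrm d\varphi,\\ \mathrm dr_k&=r_{k+1}\,\mathrm d\log R+\ell_k\,\mathrm d\varphi/\sin\varphi .\end{aligned}\tag{3.6}$$
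It follows that $\mathrm dr_0=\lambda\,\mathrm dx+\cos\varphi\,\mathrm d\theta$, and that
$$J:=y\,\partial_\varphi x|_\theta=R^2K,\qquad K:=\ell-r_1\cos\varphi .$$

Extend $x,\lambda$ oddly and $r_0,J$ evenly in $\varphi$. For $|\varphi|<\pi/2$, the substitution $\sin\psi=|\lambda|\sqrt F$ gives
$$x=\int_0^\theta\frac{\lambda F}{(1-\lambda^2F)^{1/2}},\qquad r_0=\int_0^\theta\frac1{(1-\lambda^2F)^{1/2}},\qquad J=\cos\varphi\int_0^\theta\frac F{(1-\lambda^2F)^{3/2}}.\tag{3.7}$$
In particular, the extension is regular at $\varphi=0$.

**Sizes.** For $|\varphi|\le\pi/4$, (3.7) gives $r_0\asymp\theta$, $J\asymp\theta F$ and $x\asymp\lambda J$.

For $\varphi\ge\pi/4$, (3.4) gives $r_0\asymp r_1\asymp\ell[R]$, $|r_2|+|r_3|\le Cr_0$, $x\asymp Rr_0$ and $F(r_0)\asymp R^2$. Also $K\asymp r_0$. Indeed, for $\varphi<\pi/2$, (3.7) reads $K=\cos\varphi\int_0^\varphi\ell[R\sin\psi]\,\mathrm d(\sec\psi)$. For $\varphi\ge\pi/2$ we have $K=\ell+r_1|\cos\varphi|$. Finally, $\theta\asymp\ell[R]$ on $[\pi/4,3\pi/4]$.

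Thus $\partial_\varphi x|_\theta>0$, and $x\to\pm\infty$ as $\varphi\to\pm\pi$. So $(\varphi,\theta)$ are global coordinates on the half-plane, and $\nabla r_0=(\sin\varphi,\cos\varphi)$. The function $r_0$ vanishes at the origin, and its gradient lines $\lambda=\text{const}$ issue from the origin. Hence $r_0=d$, which identifies $\varphi$, $\lambda$ and $J$. This proves (3.2) and the last sentence of the lemma.

**Derivatives.** Inverting (3.6) gives, for $0<\varphi<\pi$,
$$\nabla\log R=\frac{\sin\varphi}K(-\cos\varphi,\ \sin\varphi),\qquad\nabla\varphi=\frac{\sin\varphi}K\Big(\sin\varphi,\ -\frac{r_1-\ell\cos\varphi}\ell\Big).\tag{3.8}$$
This yields (3.1). It also yields
$$\nabla_1\log J=\frac{\sin\varphi}K\Big[-2\cos\varphi+\frac{r_1\sin^2\varphi-\ell_1\cos\varphi+r_2\cos^2\varphi}K\Big],$$
$$\nabla_2\log J=\frac{\sin^2\varphi}\ell\Big[\frac{\ell\,(2K+\ell_1+(r_1-r_2)\cos\varphi)-r_1^2}{K^2}\Big].$$

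Let $\varphi\ge\pi/4$, so that $\sin\varphi\asymp\sigma$. By (3.6) and (3.8),
$$|\nabla\varphi|\le C\sin\varphi/\theta,\qquad|\nabla r_1|+|\nabla r_2|\le C,\qquad|\nabla K|\le CK/\theta .$$
The two brackets are polynomials in $\sin\varphi$, $\cos\varphi$, $\ell'$, $\ell/K$, $r_1/K$ and $r_2/K$. Each of these is bounded and has gradient $O(1/\theta)$. The two prefactors have logarithmic gradient $O(1/\theta)$. This proves (3.3) for $|\varphi|\ge\pi/4$.

For $|\varphi|\le\pi/4$ we have $\sigma\asymp1$, and we use the coordinates $(\theta,\lambda)$. By (3.7), $|\partial_\theta^a\partial_\lambda^bJ|\le CJ\theta^{-a}y^b$ for $a+b\le2$. By (3.1),
$$\nabla_1=(y\cos\varphi/J)\,\partial_\lambda,\qquad\nabla_2=\partial_\theta-(\lambda F/J)\,\partial_\lambda .$$
The coefficients of $\partial_\lambda$ are $O(1/(\theta y))$. Their $\theta$-derivatives are $O(1/(\theta^2y))$, and their $\lambda$-derivatives are $O(1/\theta)$. This gives (3.3) in the remaining region. ∎

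From now on we work in $\Omega$. Put
$$d_0=d,\qquad d_1(x,\theta)=d(x_+,\theta),\qquad\mathcal F(\theta)=\int_0^\theta F\asymp\theta F(\theta),\qquad k_s=\sqrt{\mathcal F(2s)}.$$

**Lemma 6.** *Let $\rho=\rho_j$ and $G=G_j$.*

*(a) $|\rho-d_j|\le C\log(1+d_j)$ and $|\rho_x|\le CF(d_j)^{-1/2}$.*

*(b) Put $e_1=LG/G-1$ and $e_2=D\rho_x^2+\rho_\theta^2-1$. There are $\kappa\in(0,\frac18]$ and $\delta\in(0,\kappa/5]$ such that, where $\rho$ is large,*
$$|e_1|\le C\rho^{-2\kappa}/\theta,\qquad|e_2|\le C\rho^{-2\kappa}/\theta+C\rho^{-3/4},\qquad|\rho_\theta+1|\le\tfrac1{20}\ \text{ if }\theta\le\delta\rho .$$

*(c) For large $s$, $\rho_x\ge cx/k_s^2$ whenever $s\le\rho\le3s$ and $x\ge k_s$.*

*(d) Let $X=x/\sqrt{\mathcal F(\theta)}$ and fix $N$. As $\theta\to\infty$,*
$$e^\theta G_0\sim\mathcal F(\theta)^{-1/2}e^{-X^2/2}\ \text{ uniformly for }|X|\le N,\qquad e^\theta G_1\sim\int_X^\infty e^{-q^2/2}\,\mathrm dq\ \text{ uniformly for }X\le N.$$

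*(e) $G_1\sim G_0/\lambda$ as $d\to\infty$, uniformly for $\varphi\ge\pi/4$.*

*Proof for $j=0$.* Here $\rho_0=d+\frac12\log J$. Parts (a) and (c) follow from (3.2) and from the bound $|(\log J)_x|\le Cd^{-1}F(d)^{-1/2}$ in (3.3).

For (b), first take $D=F$. By (3.1),
$$\partial_x(Fd_x/J)+\partial_\theta(d_\theta/J)=-\lambda_{\theta x}+\lambda_{x\theta}=0.$$
This is the transport equation $Ld=\nabla d\cdot\nabla\log J$. Hence
$$e_1=\tfrac14|\nabla\log J|^2-\tfrac12L\log J=O(\sigma/\theta^2),\qquad\nabla\rho_0=(\sin\varphi,\cos\varphi)+O(\sigma/\theta).$$
Since $|\nabla_1\rho_0|+|\nabla_1^2\rho_0|\le C\sigma$, replacing $F$ by $D$ changes $e_1$ and $e_2$ by $O(\sigma\theta^{-1-c})$.

Now use $\sigma\le(\theta/d)^c$. For small $\kappa$ it gives $\sigma\theta^{-1-c}\le d^{-2\kappa}/\theta$. Separating the cases $\theta\le d^{3/4}$ and $\theta>d^{3/4}$, it also gives $\sigma/\theta\le d^{-2\kappa}/\theta+d^{-3/4}$. Finally, if $\theta/d$ is small, then $|\varphi|>3\pi/4$ and $|\sin\varphi|\le C\sigma$ is small, so $\rho_\theta$ is close to $-1$.

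In (d), (3.2) gives $\lambda^2F(d)\to0$, so $|\varphi|<\pi/4$. Then (3.7) gives $J\sim\mathcal F$, $x=(1+o(1))\lambda\mathcal F$ and $d=\theta+\frac12\lambda^2\mathcal F+o(1)$, as required.

*Proof for $j=1$.* By (3.2), $|x|\le Cd\sqrt{F(d)}$ and $J\ge c$ on $\Omega$. Hence
$$\int_{\{x':\,d(x',\theta)\ge r\}}G_0(x',\theta)\,\mathrm dx'\le Cr^Ce^{-r}\qquad(r\ge1).\tag{3.9}$$
We have $d(x',\theta)\ge d_1(x,\theta)$ for $x'\ge x$. So (3.9), together with integration over $[x_+,x_++1]$ for the lower bound, gives the first part of (a).

Let $\nu$ be the probability measure $G_0(x',\theta)\,\mathrm dx'/G_1(x,\theta)$ on $[x,\infty)$. Differentiating $G_1=\int_0^\infty G_0(x+q,\theta)\,\mathrm dq$ gives
$$\nabla\rho_1=\int\nabla\rho_0\,\mathrm d\nu,\qquad\frac{LG_1}{G_1}=\int\frac{LG_0}{G_0}\,\mathrm d\nu .$$
Averaging the bounds for $j=0$ proves the rest of (a), and all of (b) except the lower bound on $e_2$. It also proves (c), because there $\nu(d\ge8s)=O(e^{-s})$.

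For the lower bound on $e_2$, let $\varphi_1=\varphi(x_+,\theta)$. For $\varphi\ge0$, Lemma 5 gives $\partial_\varphi d|_\theta=\lambda J/y\ge c\varphi d$. Therefore $d-d_1\ge cd_1(\varphi-\varphi_1)^2$ on $[x,\infty)$. By (3.9), $\nu(d\ge d_1+d_1^{1/4})\le C/d_1$. Consequently
$$\Big|\int(\sin\varphi,\cos\varphi)\,\mathrm d\nu\Big|\ge\int\cos(\varphi-\varphi_1)\,\mathrm d\nu\ge1-Cd_1^{-3/4},$$
which completes (b).

For (d), the functions $q\mapsto\sqrt{\mathcal F}e^\theta G_0(q\sqrt{\mathcal F},\theta)$ converge locally uniformly to $e^{-q^2/2}$. Where $d\le5\theta/4$ they are bounded by $Ce^{-cq^2}$, by (c) for $j=0$ with $s=\theta/2$. The rest is negligible by (3.9). So they converge in $L^1(\mathbb R)$, which gives (d).

For (e), write
$$\lambda G_1/G_0=\int_0^\infty\exp\big(\rho_0(x,\theta)-\rho_0(x+q/\lambda,\theta)\big)\,\mathrm dq .$$
We have $|\lambda_x|\le1/J$, $\lambda^2J\asymp d$ and $(\log J)_x=O(\lambda/d)$. So the integrand tends to $e^{-q}$. It is at most $e^{-cq}$ until $d$ has doubled, and the rest is negligible by (3.9). ∎

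## 4. Barriers

In Sections 4 and 5, $\rho$ is $\rho_j$ plus a fixed constant. This does not affect Lemma 6(a)–(c). Fix $M\ge0$ and put
$$\xi=\rho-2t+\tfrac32\log t,\qquad\zeta=\xi+M+20,\qquad\eta=\zeta/\sqrt t,\qquad\omega=\zeta e^{-\eta},$$
$$Q=\{t\ge s,\ \xi\ge-M\},\qquad\mathcal G=\omega\big[t^{-1-\kappa}(1+1/\eta)+\theta^{-1-\kappa}\big].$$
The starting time $s$ is always large in terms of $M$. In particular, $s\ge(M+20)^2$ and $\rho\ge\max(t,\theta/2)$ on $Q$. Constants $c,C$ do not depend on $M$, on $s$, or on the parameter $\gamma$ below. Constants $C_M$ may depend on $M$.

Let $v=v(t,\xi)$, and let primes denote $\partial_\xi$. Since $L\rho=e_2-e_1$, a direct computation gives
$$e^\xi\mathcal M(e^{-\xi}v)=Hv+\tfrac3{2t}v'-e_2(v''-v')+e_1(v'-v),\qquad Hv:=v_t-v''-\tfrac3{2t}v .$$
Define
$$\|v\|=\sup_Q\Big(\frac{|v|}\omega+\frac{|v'|+|v''|}{(1+\eta)e^{-\eta}}\Big).$$
We have $(1+\eta)e^{-\eta}=t^{-1/2}(1+1/\eta)\omega\le\omega$ and $\rho^{-2\kappa}\le Ct^{-\kappa}\theta^{-\kappa}$. So Lemma 6(b) gives
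$$\big|e^\xi\mathcal M(e^{-\xi}v)-Hv\big|\le C\|v\|\,t^{-\kappa}\mathcal G,\qquad|\partial_\theta(e^{-\xi}v)|\le C\|v\|e^{-\xi}\omega.\tag{4.1}$$

Next,
$$H\omega=\frac\omega t\Big(\frac\eta2+\frac2\eta-\frac52\Big)\ge-\frac\omega{2t},\qquad H(\zeta e^{-\eta^2/4})=0 .$$
For $0<\gamma<1$ let $t_\gamma=t-s+\gamma^2s$, which lies in $[\gamma^2t,t]$. Define
$$v_1=(s/t)^\kappa\omega+A_1\big(1-(s/t)^\kappa\big)\zeta e^{-\eta^2/4},\qquad v_2=(\gamma^2t/t_\gamma)^{3/2}\,\zeta e^{-\zeta^2/(4t_\gamma)}.$$
Fix $A_1\ge1$ so large that
$$\frac\eta2+\frac2\eta-\frac52-\kappa+A_1\kappa e^{\eta-\eta^2/4}\ge1+\frac1\eta\qquad\text{for all }\eta>0.$$
Then
$$Hv_1\ge s^\kappa t^{-1-\kappa}(1+1/\eta)\omega,\qquad Hv_2=0,\qquad\|\omega\|+\|v_1\|+\|v_2\|\le C.\tag{4.2}$$

To handle the boundary, let $\beta(\theta)=e^{-3(\theta-1)/2}+\frac1{10}\theta^{-\kappa}$ and put
$$W_0=e^{-\xi}(\beta\omega+A_2s^{-\kappa}v_1),\qquad W_i=e^{-\xi}v_i+A_3W_0\quad(i=1,2).$$

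**Lemma 7.** *The constants $A_2,A_3$ can be chosen independently of $M,s,\gamma$ so that, for $i=0,1,2$,*
$$\mathcal MW_i\ge ce^{-\xi}\mathcal G\ \text{ in }Q,\qquad\partial_\theta W_i\le-ce^{-\xi}\omega\ \text{ on }Q\cap\{\theta=1\}.$$

*Proof.* Let $\Phi=e^{-\xi}\omega$. Then $\Phi_\theta=b\Phi$ with $b=-\rho_\theta(1-1/\zeta+t^{-1/2})$. The function $b$ is bounded, and $0.9\le b\le1.1$ if $\theta\le\delta t$. We have
$$\mathcal M(\beta\Phi)=\beta\mathcal M\Phi-(\beta_{\theta\theta}+2b\beta_\theta)\Phi .$$
Also $\beta_\theta\le-c\theta^{-1-\kappa}$, $\beta_{\theta\theta}\le\frac32|\beta_\theta|$ and $\beta\le\theta|\beta_\theta|/\kappa$.

For $\theta\le\delta t$ these give $-\beta_{\theta\theta}-2b\beta_\theta-\beta/(2t)\ge0.2|\beta_\theta|$. For $\theta\ge\delta t$, each of these three terms is $O(t^{-1-\kappa})$. By (4.1), in both cases,
$$e^\xi\mathcal M(\beta\Phi)\ge(c\theta^{-1-\kappa}-Ct^{-1-\kappa})\omega-Ct^{-\kappa}\mathcal G .$$
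At $\theta=1$ we have $(\beta\Phi)_\theta\le(-1.5+1.21)\Phi\le-\Phi/4$.

By (4.1) and (4.2), the claims for $W_0$ follow on taking $A_2$ and then $s$ large. The claims for $W_1$ and $W_2$ follow on taking $A_3$ large. ∎

Directly from the definitions,
$$W_1\ge e^M\ \text{ on }\{\xi=-M\},\qquad W_1\le Ce^{-\xi}\omega\big(e^{-\eta}+(s/t)^\kappa+\beta\big)\ \text{ in }Q,\tag{4.3}$$
$$W_0\ge\beta e^{-\xi}\omega,\qquad W_1\ge e^{-\xi}\omega,\qquad W_2\ge\zeta e^{-\xi-\eta^2/(4\gamma^2)}\qquad\text{at }t=s.\tag{4.4}$$

Our approximate solution is
$$a=U(\xi)\,e^{-\eta^2/4}.$$

**Lemma 8.** *In $Q$ we have $|\mathcal Ra|\le C_Mt^{-\kappa}e^{-\xi}\mathcal G$. At $\theta=1$ we have $0\le a_\theta\le C_Me^{-\xi}\omega$.*

*Proof.* Put $E=e^{-\eta^2/4}$, $V=e^\xi U$ and $n(v)=1-f(v)/v$. The function $n$ is Lipschitz and $n(0)=0$. The wave equation gives $V''=n(U)V$, which is $O(e^{-\xi/2})$ at $+\infty$. Hence $V'$ and $\zeta V'-V$ are bounded on $\{\xi\ge-M\}$, and $\|VE\|\le C_M$. By (4.1),
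$$e^\xi\mathcal Ra=(\zeta V'-V)\frac Et+\big(n(UE)-n(U)\big)VE+O(C_Mt^{-\kappa}\mathcal G).$$
Since $1-E\le\zeta^2/(4t)$, the first two terms are bounded by $C_ME/t\le C_Mt^{-3/2}\omega/\eta$. This proves the first claim.

At $\theta=1$ we have $a_\theta=a_\xi\rho_\theta\ge0$. The upper bound follows from (4.1). ∎

## 5. Proof of Theorem 1(i)

**A bound at a fixed time.** For fixed $s$,
$$P_sh_j\le C_se^{-2\rho}.$$
Indeed, let $d_j(z)$ be large. Outside an event of probability $Ce^{-cd_j^2/s}$, the trait moves by at most $\delta d_j/2$ up to time $s$. In that case $\theta_s\le\bar\theta$ forces $\theta\le\delta d_j$. Lemma 5 then gives $|x|\ge cd_j\sqrt{F(d_j)}$, with $x>0$ if $j=1$. The conditional variance of $x_s$ is at most $CsF(d_j)$. Hence
$$P_sh_j\le Ce^{-cd_j^2/s}+e^{-cd_j\sqrt{F(d_j)}},$$
which proves the claim.

**Upper bounds.** Take $M=0$ and fix $s$. By (2.1) and (4.4), $u\le CW_1$ at time $s$. Lemma 4, applied with $0$ in place of $a$, extends this to $Q$. Now use (4.3) for $\xi\ge0$, and $u\le1$ for $\xi\le0$. We find $C_1$, independent of $M$, such that for every $M$ and all large $t$,
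$$u+a\le C_1e^{-\xi}\omega\,(e^{-\eta}+t^{-\kappa}+\beta)\le4C_1e^{-\xi}\omega\qquad\text{on }\{\xi\ge-M\}.\tag{5.1}$$
This proves the upper bound in Theorem 1(i).

For type 1 data we need one more estimate. Let $\tilde u(t,\theta)$ be the solution with datum $u_-$, and let a check accent denote the reflection $x\mapsto-x$. For each $\varepsilon'>0$,
$$|u_0-u_-|\le\varepsilon'h_1+C_{\varepsilon'}\check h_1 .$$
Given $\varepsilon=e^{-M}$, fix $s$ and then take $\varepsilon'$ small. By (2.1), (4.3), (4.4) and Lemma 4, $|u-\tilde u|\le\varepsilon W_1+C_\varepsilon\check W_1$ on $Q\cap\check Q$. So for large $t$,
$$|u-\tilde u|\le C\varepsilon\,e^{-\xi}\omega+C_\varepsilon e^{-\check\xi}\check\omega\qquad\text{on }\{\xi\ge-M,\ \check\xi\ge-M\}.\tag{5.2}$$

**Lower bound.** By the hair-trigger effect, $u\to1$ uniformly on each set $\{\rho\le r\}$. For $j=0$ this set is compact. For $j=1$ it lies in a left half-strip, and we compare $u_0$ with the left translates of one compactly supported datum.

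Fix $M$. By Lemmas 7 and 8, $e^{-M}\mathcal MW_1\ge|\mathcal Ra|$ if $s$ is large. At $t=s$, the function $a-e^{-M}W_1$ is negative for large $\rho$, and it never exceeds $U(-M)<1$. On $\{\xi=-M\}$ it is negative. Lemma 4 therefore gives, for all large $T$,
$$u(t+T,z)\ge(a-e^{-M}W_1)(t,z)\qquad\text{in }Q.\tag{5.3}$$
On $\{\xi=-M/2\}$ the right side is at least
$$U(-M/2)-C(M+20)e^{-M/2}-o(1)\qquad(t\to\infty).$$
For large $M$ this exceeds $1-\varepsilon$ from some time $s_1$ on, and $s_1$ does not depend on $T$.

Increase $T$ so that $u(s_1+T,\cdot)\ge1-\varepsilon$ where $\xi(s_1,\cdot)\le-M/2$. The constant $1-\varepsilon$ is a subsolution, so $u(t+T,z)\ge1-\varepsilon$ whenever $t\ge s_1$ and $\xi(t,z)\le-M/2$. Since $\xi(t,z)\le\xi(t+T,z)+2T$, this proves Theorem 1(i). ∎

Taking one large $M$ in (5.3) also gives, for large $t$,
$$u\ge c\,\xi e^{-\xi}\qquad\text{where }\xi=\sqrt t.\tag{5.4}$$

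## 6. The diffusive zone near the $\theta$-axis

In this section $\rho=\rho_j$.

**Proposition 9.** *There are $\alpha>0$ and a sequence of times $s\to\infty$ along which, for every $N$,*
$$u(s,z)=(\alpha+o(1))\,\xi e^{-\xi-\xi^2/(4s)}$$
*uniformly for $1/N\le\xi/\sqrt s\le N$ and $|x|\le Nk_s$. If $j=1$, the last condition can be relaxed to $x\le Nk_s$.*

*Proof.* **Rescaling.** Along a sequence $s\to\infty$, the convex functions $\mathcal F(2s\tau)/k_s^2$ converge in $C^1_{\rm loc}(0,\infty)$ to a function $S(\tau)$. It satisfies $S'>0$, $S(1)=1$, and $S(\tau)\le\tau$ for $\tau\le1$. For $\tau,Y>0$ put
$$v_s(\tau,X,Y)=k_s^{1-j}\,s\,e^{\sqrt sY}\,u(s\tau,\ k_sX,\ 2s\tau+\sqrt sY),$$
$$g_0=S^{-1/2}e^{-X^2/(2S)},\qquad g_1=\int_{X/\sqrt S}^\infty e^{-q^2/2}\,\mathrm dq,$$
$$\Pi=\tau^{-3/2}Ye^{-Y^2/(4\tau)},\qquad\Pi^+=\tau^{-3/2}Ye^{-Y/\sqrt\tau}.$$

By Lemma 6(d), $k_s^{1-j}e^\theta G_j\to g_j$ and $\xi=\sqrt sY+O(\log s)$, locally uniformly. So under the rescaling that defines $v_s$, the function $e^{-\xi}\omega$ tends to $g_j\Pi^+$, and $\xi e^{-\xi-\xi^2/(4t)}$ tends to $g_j\Pi$.

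The function $v_s$ solves
$$\partial_\tau v_s=\frac{sD(\theta)}{k_s^2}\,\partial_X^2v_s+\partial_Y^2v_s-s\,n(u)\,v_s .$$
By (5.1), $v_s$ is locally bounded and $s\,n(u)\to0$ locally uniformly. Interior parabolic estimates give a subsequence converging locally uniformly to a solution of
$$v_\tau=\tfrac12S'(\tau)v_{XX}+v_{YY},\qquad0\le v\le Cg_j\Pi^+.$$

This solution is bounded on compact time intervals and vanishes at $Y=0$. Hence, for $0<\tau'<\tau$,
$$v(\tau,X,Y)=\iint\mathcal K\;Y'v(\tau',X',Y')\,\mathrm dX'\,\mathrm dY'.\tag{6.1}$$
Here $\mathcal K$ is a product of two factors. The first is the Gaussian density in $X-X'$ with variance $S(\tau)-S(\tau')$. The second is the Dirichlet heat kernel of the half-line at time $\tau-\tau'$, divided by $Y'$. For fixed $\tau$, both are bounded uniformly in small $\tau'$. As $(\tau',X',Y')\to0$, $\mathcal K$ tends to an absolute constant times $g_0\Pi$.

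**The case $j=0$.** The measures $Y'g_0\Pi^+\,\mathrm dX'\,\mathrm dY'$ at time $\tau'$ have constant mass, and they concentrate at the origin as $\tau'\to0$. Let $\tau'\to0$ in (6.1) along a sequence on which $\iint Y'v$ converges. This gives $v=\alpha g_0\Pi$ for some $\alpha\ge0$.

**The case $j=1$.** Rescale $\tilde u$ in the same way. By (5.1) and (5.2), a further subsequence $\tilde v_s$ converges to a solution $\tilde v(\tau,Y)$ of the heat equation, with
$$0\le\tilde v\le C\Pi^+,\qquad|v-\tilde v|\le\big(C\varepsilon+C_\varepsilon g_1(\tau,-X)\big)\Pi^+ .$$
The preceding argument in one variable gives $\tilde v=\sqrt{2\pi}\,\alpha\Pi$ for some $\alpha\ge0$.

We have $g_1(\tau,X)+g_1(\tau,-X)=\sqrt{2\pi}$ and $g_1(\tau,|X|)\le C\sqrt S\,g_0$. Treating $X\ge0$ and $X\le0$ separately, we obtain
$$|v-\alpha g_1\Pi|\le(C\varepsilon+C_\varepsilon\sqrt S\,g_0)\Pi^+ .$$
Apply (6.1) to this difference and let $\tau'\to0$. This gives $|v-\alpha g_1\Pi|\le C\varepsilon$ at $\tau=1$. As $\varepsilon$ is arbitrary, $v=\alpha g_1\Pi$ there.

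The convergence at $\tau=1$ is also uniform as $X\to-\infty$. Indeed, $\rho_1$ increases with $x$, and $e^{-\xi}\omega$ decreases with $\xi$. So (5.2) and Lemma 6(d) give, uniformly for $Y$ in compact subsets of $(0,\infty)$,
$$\limsup_s\sup_{X\le-N'}|v_s-\tilde v_s|\le C\varepsilon+C_\varepsilon g_1(1,N').$$
Now let $N'\to\infty$ and then $\varepsilon\to0$.

**Conclusion.** Consider a point of the set in the statement. It has $d_j\sim2s$. By (3.2), $\lambda^2F(d)\to0$ at that point if $j=0$, and at $(x_+,\theta)$ if $j=1$. By Lemma 5, $\theta\asymp s$. Lemma 6(d) then gives $Y=\xi/\sqrt s+o(1)$. So the convergence of $v_s(1,\cdot)$ proves the asymptotic formula. Finally, $\alpha>0$ by (5.4). ∎

## 7. Proof of Theorem 1(ii)

Put $c_\infty=-\log\alpha$, and use Sections 4 and 5 with $\rho=\rho_j+c_\infty$. With this $\rho$, Proposition 9 holds with $1$ in place of $\alpha$.

Fix a large $M$ and let $\varepsilon=\gamma=e^{-M}$. Let $s$ be a large term of the sequence in Proposition 9. A superscript $\pm$ will denote evaluation at $(t,x\mp k_s,\theta)$. On
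$$Q^*=\{t\ge s,\ \min(\xi,\xi^+,\xi^-)\ge-M\}$$
consider
$$w=\varepsilon(W_1+W_1^++W_1^-)+6C_1W_2+A_MW_0 .$$

We check the hypotheses of Lemma 4. By Lemmas 7 and 8 and translation invariance, we can fix $A_M\ge\max(1,C_1)$, independent of $s$, so that $\mathcal Mw\ge|\mathcal Ra|$ in $Q^*$ and $w_\theta\le-|a_\theta|$ at $\theta=1$. On the lateral boundary of $Q^*$, (4.3) gives $w\ge1\ge|u-a|$.

It remains to show that $|u-a|\le w$ at $t=s$. We use (4.4) and (5.1), and choose $N$, then $N'$, then $s$ large.

1. **If $\eta\le\varepsilon$,** then $6C_1W_2\ge4C_1e^{-\xi}\omega\ge|u-a|$.

2. **If $\eta\ge N$,** then $|u-a|\le(\varepsilon+C_1\beta)e^{-\xi}\omega\le\varepsilon W_1+A_MW_0$.

3. **If $\varepsilon\le\eta\le N$ and $x\ge N'k_s$,** then Lemma 6(a) gives $\rho=2s+O(\sqrt s)$ on the segment from $x-k_s$ to $x$. Lemma 6(c) gives $\xi-\xi^+\ge c(N'-1)$. Since $\partial_\xi\log(e^{-\xi}\omega)\le-0.9$,
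$$\varepsilon W_1^+\ge\varepsilon e^{0.9c(N'-1)}e^{-\xi}\omega\ge4C_1e^{-\xi}\omega\ge|u-a|.$$
For $j=0$, the case $x\le-N'k_s$ is symmetric and uses $W_1^-$.

4. **At all remaining points** Proposition 9 applies. Also $a=(1+o(1))\xi e^{-\xi-\xi^2/(4s)}$ there. So $|u-a|=o(1)e^{-\xi}\omega\le\varepsilon W_1$.

Lemma 4 now gives $|u-a|\le w$ in $Q^*$. We may also assume that $A_Ms^{-\kappa}\le\varepsilon$.

Keep $s$ fixed and let $t\to\infty$. By Lemma 6(a), $\xi^\pm-\xi\to0$ uniformly on $\{\xi\ge-M/2\}$, so this set eventually lies in $Q^*$. On it, for large $t$,
$$W_1+W_1^++W_1^-\le C\zeta e^{-\xi},\qquad W_0\le C(\beta+s^{-\kappa})\zeta e^{-\xi},\qquad v_2\le2\varepsilon^3\zeta .$$
On the same set, $\zeta e^{-\xi}\le(M+20)e^{M/2}$, and $a-U(\xi)\to0$ uniformly. Hence
$$|u-U(\xi)|\le C\big(e^{-M}+A_M\beta(\theta)\big)(M+20)e^{M/2}+o(1)\qquad\text{on }\{\xi\ge-M/2\}.$$
As $t$ and $\theta$ tend to infinity, the right side tends to $C(M+20)e^{-M/2}$.

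On $\{\xi\le-M/2\}$, both $u$ and $U(\xi)$ are close to $1$ when $M$ and $t$ are large, by part (i). Letting $M\to\infty$ proves (ii). ∎

## 8. Proof of Corollary 2

**The curve $\varphi=\pi/2$.** Along this curve, $x$ and $d$ increase from $0$ to $\infty$ with $R=1/\lambda$, by (3.6). For $x>0$, let $\theta_*$ and $d_*(x)$ be the trait and the distance at the point of the curve above $x$.

By (3.7), $d_*=\lambda x+\Sigma(\lambda)$. Also $\mathrm dd_*=\lambda\,\mathrm dx$. So $\Sigma'(\lambda)=-x$, and $\Sigma$ is convex. Therefore
$$d_*(x)=\min_{\lambda>0}\big(\lambda x+\Sigma(\lambda)\big),$$
and $\mathcal X$ is the inverse function of $d_*$.

**Minimizing over the trait.** Fix a large $x$. By (3.5) and (3.8), $d_{\theta\theta}=-\varphi_\theta\sin\varphi>0$. Moreover $d_{\theta\theta}\asymp1/d_*$ for $|\theta-\theta_*|\le cd_*$, and $d_\theta=0$ at $\theta_*\asymp d_*$.

If $|\theta-\theta_*|\ge d_*^{2/3}$, then $d\ge d_*+cd_*^{1/3}$. By Lemma 6(a), $\rho_j(x,\theta)-\rho_j(x,\theta_*)\to\infty$ uniformly in this range.

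If $|\theta-\theta_*|\le d_*^{2/3}$, then $\log J$ and $\log\lambda$ differ by $o(1)$ from their values at $\theta_*$. Using Lemma 6(e) when $j=1$, we get $\rho_j(x,\theta)\ge\rho_j(x,\theta_*)-o(1)$.

At $\theta_*$ we have $J=R^2\ell[R]$. So
$$\rho_j(x,\theta_*)=d_*+\Lambda(d_*)+o(1),\qquad\Lambda(d_*):=\tfrac12\log\ell[R]+(1-j)\log R .$$
By (3.6), $0\le\Lambda'(r)\le C/r$. Theorem 1 now gives, as $t,x\to\infty$,
$$\sup_\theta u(t,x,\theta)=U\big(d_*+\Lambda(d_*)-2t+\tfrac32\log t+c_\infty\big)+o(1).$$
Consequently
$$d_*(X_\mu(t))=2t-\tfrac32\log t-\Lambda(2t)-c_\infty+U^{-1}(\mu)+o(1).$$

Since $\ell[R]\asymp d_*$ and $R^2\asymp F(d_*)$,
$$\Lambda(2t)=\tfrac12\log t+\tfrac{1-j}2\log D(t)+O(1).$$
If $\theta F'/F\to p$, then $\ell[qR]/\ell[R]\to q^{2/p}$. By dominated convergence in (3.4), the ratios $\ell[R]/d_*$ and $R^2/F(d_*)$ converge. Hence so does the $O(1)$ term. This proves the general formula.

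**Powers.** For $F=\theta^p$, (3.4) gives
$$d_*=\frac{\sqrt\pi\,\Gamma(1+1/p)}{\Gamma(1/2+1/p)}R^{2/p},\qquad x=\frac2{2+p}Rd_* .$$
So $\mathcal X(r)=c_p(r/2)^{1+p/2}$.

If $F=(\theta+b)^p$ for large $\theta$, then $\Sigma$ changes by $-b+o(1)$ as $\lambda\to0$. So $\mathcal X(r)=c_p\big((r+b+o(1))/2\big)^{1+p/2}$. A Taylor expansion finishes the proof. ∎

## 9. Proof and consequences of Theorem 3

Since $D\to\infty$, there are arbitrarily large $K$ with $D(K)=\max_{[1,K]}D$. We use only such $K$. Put $D_K(\theta)=D(\max(\theta,K))\ge D(\theta)$, and let $\operatorname{dist}_K$ be the corresponding distance.

To *raise* a path is to replace $\theta$ by $\max(\theta,K)$ along it. The $D$-length of the raised path is at most the $D_K$-length of the original. Hence
$$\operatorname{dist}-2K\le\operatorname{dist}_K\le\operatorname{dist}.$$

**Proof of (i).** Fix $\tau>0$ and let $\mathsf S=\sqrt2\sup_{[0,\tau]}|\mathsf B|$. For $t\le\tau$, write $x_t-x=\mathsf N\,(2\int_0^tD(\theta_r)\,\mathrm dr)^{1/2}$, where $\mathsf N$ is standard normal and independent of $\mathsf B$.

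Join $z$ to $z_t$ by moving vertically to the visited trait at which $D_K$ is largest, then horizontally, then vertically. This gives
$$\operatorname{dist}_K(z,z_t)\le3\mathsf S+\sqrt{2\tau}\,|\mathsf N|.\tag{9.1}$$
Using the straight segment instead gives
$$\operatorname{dist}_K(z,z_\tau)\le q_K\,(2\tau\mathsf N^2+2\mathsf B_\tau^2)^{1/2},\qquad q_K^2=\sup_{|\theta'-\theta''|\le2\mathsf S}\frac{D_K(\theta')}{D_K(\theta'')}.$$
By hypothesis, $q_K\to1$ almost surely as $K\to\infty$.

In polar coordinates, $\mathbb E\exp\big((2\tau\mathsf N^2+2\mathsf B_\tau^2)^{1/2}\big)=O(\sqrt\tau\,e^\tau)$ for large $\tau$. Fix $\tau$ so that this expectation is less than $e^{(1+\varepsilon/2)\tau}$. By dominated convergence, with (9.1) as the dominating bound, we have for large $K$
$$\sup_z\mathbb E_z\,e^{\operatorname{dist}_K(z,z_\tau)}\le e^{(1+\varepsilon/2)\tau}.$$
The Markov property and (9.1) give $\mathbb E_z\,e^{\operatorname{dist}(z,z_t)}\le Ce^{(1+\varepsilon/2)t}$ for all $t$. By (2.1),
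$$u(t,z)\le C\exp\big((2+\varepsilon/2)t-\operatorname{dist}(z,\operatorname{supp}u_0)\big).$$
This proves (i).

**Proof of (ii).** By [AW], a nonzero solution of $v_t=\Delta v+f(v)$ in $\mathbb R^2$ with values in $[0,1]$ tends to $1$ uniformly on the disc of radius $ct$, for every $c<2$.

Around $z=(x,\theta)$ use the coordinates $\big((x'-x)/\sqrt{D(\theta)},\ \theta'-\theta\big)$. As $\theta\to\infty$, $L$ tends to $\Delta$ and $\operatorname{dist}$ tends to the Euclidean distance, locally uniformly. Take as datum a fixed continuous bump of height $\varepsilon$ supported in the disc of radius $\frac12$. By interior estimates and uniqueness, the solution converges locally uniformly to the planar one. So there are $\tau$ and $K$ with the following property.

> (A) If $\theta\ge K$ and $u(t,\cdot)\ge\varepsilon$ on $B(z,1)$, then $u(t+t',\cdot)\ge1-\varepsilon$ on $B(z,(2-\varepsilon/2)\tau+1)$ for $\tau\le t'\le2\tau$.

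Now let $\theta\le K$. After a translation in $x$, the ball $B(z,1)$ contains one of finitely many fixed rectangles, and $B(z,K+1)$ lies in a fixed compact set. The hair-trigger effect gives $T_0$ with the following property.

> (B) If $\theta\le K$ and $u(t,\cdot)\ge\varepsilon$ on $B(z,1)$, then $u(t+t',\cdot)\ge1-\varepsilon$ on $B(z,K+1)$ for $t'\ge T_0$.

Raise an almost minimizing path from $z'$ to $z$. Use (B) at its two ends if necessary. Use (A) along the raised path, in steps of length at most $(2-\varepsilon/2)\tau$, allowing steps of length zero. This gives $u(t,z)\ge1-\varepsilon$ whenever
$$t\ge\frac{\operatorname{dist}(z,z')}{2-\varepsilon/2}+2T_0+2\tau ,$$
which proves (ii). ∎

**The theorem of [HPS].** Let $D$ be regularly varying of index $p>0$. By the uniform convergence theorem [BGT, Theorem 1.5.2], $D(1+\theta/\varepsilon)/D(1/\varepsilon)\to\theta^p$ uniformly on bounded intervals. In particular, Theorem 3 applies.

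In the rescaled variables, paths of bounded length starting in a bounded set have bounded trait. Raising them to $\{\theta\ge\delta\}$ adds at most $2\delta+o(1)$ to their length. Hence $\varepsilon\operatorname{dist}\to\bar d$ locally uniformly.

Since $T$ in Theorem 3 does not depend on the datum, the conclusion of [HPS] follows for every nonzero continuous rescaled datum, whatever its positivity set. For a fixed nonzero continuous datum with compact support, the rescaled support shrinks to the origin. By Section 8, the largest value of $x$ on the $\bar d$-ball of radius $2$ about the origin is $c_p$. This proves (1.1).

**Failure for $D=e^\theta$.** Let $u_0$ have compact support, let $t\ge1$, and define $\mathsf S$ with $\tau=1$. The conditional density of $x_t$ is at most $Ce^{(\mathsf S-\theta)/2}$. Also $\mathbf 1_{\theta_t\le\bar\theta}\le Ce^{-\theta-\sqrt2\mathsf B_t}$. So (2.1) gives $u\le Ce^{2t-3\theta/2}$. The speed in the trait direction is therefore at most $4/3$, and conclusion (ii) of Theorem 3 fails.
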